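\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,centering]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ek}{e^{k\cdot x}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Unique continuation with a large drift]{Unique continuation for the Laplacian with a large real drift in weak $L^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B60; secondary 35J15, 35B50}
\keywords{Unique continuation, critical drift, weak Lebesgue spaces, Carleman inequalities, logarithmically supercritical coefficients}

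\begin{abstract}
Unique continuation from open sets is proved for $\Delta u=b\cdot\nabla u$ in dimension $n\ge3$, for every real vector field $b$ in weak $L^n$. For this equation the result removes the smallness assumption of Lu and Wolff \cite{LW97}. It also covers the supercritical Orlicz class $L^n(\log L)^{-1}$. A smooth compactly supported solution shows that unique continuation fails in $L^n(\log L)^{-\gamma}$ when $\gamma>2n$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be open and connected. This paper concerns the equation
\begin{equation}\label{MainEq}
  \Delta u=b\cdot\nabla u\qquad\text{in }\Omega,
\end{equation}
where $b:\Omega\to\R^n$ is a measurable vector field, with no condition on its divergence. For real functions, \eqref{MainEq} is another way of writing the inequality $|\Delta u|\le W|\nabla u|$, with $|b|\le W$. We ask how singular $b$ may be if every solution that vanishes on an open set is to vanish identically.

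For the inequality $|\Delta u|\le V|u|$, Jerison and Kenig \cite{JK85} proved unique continuation when $V\in L^{n/2}_{\rm loc}$. In an appendix to their paper Stein allowed $V$ to be small in weak $L^{n/2}$. Gradient terms are harder, because the corresponding Carleman inequalities are false. Wolff \cite{W92} reached $W\in L^n_{\rm loc}$ by adapting the weight to the solution; see also Koch and Tataru \cite{KT01}. Lu and Wolff \cite{LW97} then treated $W$ in the weak space $L^{n,\infty}$, under the condition
\begin{equation}\label{LW}
  \lim_{r\to0}\|W\|_{L^{n,\infty}(B(x,r))}\le\epsilon_n\qquad\text{for every }x\in\Omega,
\end{equation}
where $\epsilon_n$ is a small dimensional constant. Quantitative results for drifts in Lebesgue spaces can be found in \cite{MV12,DZ17,CET24}.

There are also negative results. For $n\ge4$, Wolff \cite{W94} found a nontrivial function with $|\Delta u|\le C|x|^{-1}|\nabla u|$ that vanishes to infinite order at the origin. Thus \emph{strong} unique continuation does require smallness in weak $L^n$. Koch and Tataru \cite{KT02}, following Kenig and Nadirashvili \cite{KN00}, constructed compactly supported solutions with drift in $L^q$, for any $q<n$. To our knowledge, continuation from open sets for large drifts in weak $L^n$, $n\ge3$, has remained undecided.

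This is the borderline case for the scaling of the equation,
\[
  u(x)\to u(\lambda x),\qquad b(x)\to\lambda b(\lambda x),
\]
which preserves the norms of $b$ in $L^n$ and in $L^{n,\infty}$. The first norm becomes small on small balls, while the second need not. For instance, let $(x_j)$ be a dense sequence and $\lambda$ a large constant. Then $W=\lambda\sum_j2^j\one_{B(x_j,2^{-j})}$ belongs to $L^{n,\infty}$ and violates \eqref{LW} at every point.

We prove that no smallness is needed for \eqref{MainEq}, and that $b$ may even be logarithmically supercritical. We truncate the drift at height $\Lambda$, so that $\int|b|^n$ grows only like $\log\Lambda$, and follow the dependence of each estimate on this integral. The maximum principle gives an $L^1$ bound for the inverse operator, which makes the truncation error harmless. It also shows that tall concentrations of the drift have little effect at a given frequency, even when they are large in $L^n$. What is left of the drift is small on most balls, and there Wolff's argument applies. Finally, smallness is carried along a chain of such balls, whose radii have a divergent sum.

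Section~\ref{s:main} contains the statements and reduces the main theorem to an iteration lemma. The estimates for bounded drifts are in Section~\ref{s:prelim}, and the iteration lemma is proved in Section~\ref{s:iter}. The counterexample is built in Section~\ref{s:example}.

\subsection{Notations}
We write $B(x,r)$ for an open ball, $B_r=B(0,r)$, $|E|$ for the Lebesgue measure of $E$, and $\|\cdot\|_t$ for the norm of $L^t$. We say that $b\in L^n(\log L)^{-\gamma}$ if
\[
  \int\frac{|b|^n}{\log^\gamma(2+|b|)}\,dx<\infty .
\]
Throughout the paper,
\[
  L=\Delta-b\cdot\nabla,\qquad \D w=|\nabla w|+|w|,\qquad
  p=\frac{2n}{n+2},\qquad p'=\frac{2n}{n-2},
\]
so that $\frac1p=\frac12+\frac1n$. The notation $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. In Sections~\ref{s:prelim} and~\ref{s:iter} the positive constants $c,C$, and the implicit ones, depend only on $n$.

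\section{Main result}\label{s:main}

Our hypothesis on the drift is that for every compact $K\subset\Omega$ there is $C_K$ such that
\begin{equation}\label{Hyp}
  \int_K\min(|b|,\Lambda)^n\,dx\le C_K\log\Lambda\,(\log\log\Lambda)^{n-1}
  \qquad\text{for all }\Lambda\ge16 .
\end{equation}
It holds, even without the last factor, if $b$ is locally in $L^{n,\infty}$ or in $L^n(\log L)^{-1}$. In the first case use the layer cake formula. In the second use $\min(s,\Lambda)^n\lesssim s^n\log\Lambda/\log(2+s)$.

By \eqref{Hyp}, $|K\cap\{|b|>\Lambda\}|\lesssim\Lambda^{-n}\log^2\Lambda$. Hence, for each $1\le t<n$, we have $b\in L^t(K)$, and there is $\kappa\in(0,1)$ with
\begin{equation}\label{Tail}
  \|b\one_{\{|b|>\Lambda\}}\|_{L^t(K)}\le\Lambda^{-\kappa}\qquad\text{for all large }\Lambda .
\end{equation}
In particular the product $b\cdot\nabla u$ in the next definition is locally integrable.

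\begin{defn}
A weak solution of \eqref{MainEq} is a function $u\in W^{1,s}_{\rm loc}(\Omega)$, for some $s>\frac n{n-1}$, that satisfies the equation in the sense of distributions.
\end{defn}

This class contains all solutions in $H^1_{\rm loc}$.

\begin{thm}\label{MainThm}
Let $n\ge3$, let $\Omega\subset\R^n$ be open and connected, and let $b:\Omega\to\R^n$ satisfy \eqref{Hyp}. If a weak solution of \eqref{MainEq} vanishes on a nonempty open set, then it vanishes in $\Omega$.

In particular this holds for every real $b\in L^{n,\infty}_{\rm loc}(\Omega)$, whatever its norm, and for every real $b$ that is locally in $L^n(\log L)^{-1}$.
\end{thm}

The hypothesis cannot be weakened by an arbitrary power of the logarithm.

\begin{thm}\label{Example}
Let $n\ge3$ and $\gamma>2n$. There are a nonzero real $u\in C_c^\infty(\R^n)$ and a real vector field $b\in L^n(\log L)^{-\gamma}$ such that $\Delta u=b\cdot\nabla u$ almost everywhere.
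\end{thm}

Theorem~\ref{MainThm} is obtained by repeated use of the following three-ball estimate. It involves a single frequency $M$, and it allows $\int|b|^n$ to be proportional to $M$. We fix $Q=225$.

\begin{lemma}[Iteration Lemma]\label{IterLemma}
There is $\epsilon_0=\epsilon_0(n)>0$ such that, for every $A\ge1$, there exist $\delta\in(0,1)$ and $M_0$ with the following property. Let $M\ge M_0$, and let $b=b_0+b_1$ be a real vector field on $B_{32}$ with
\begin{equation}\label{IterDrift}
  \|b\|_\infty\le e^{AM},\qquad \|b\|_n^n\le\delta M,\qquad
  \|b_0\|_n\le\epsilon_0,\qquad \|b_1\|_2\le M^{-2n-2}.
\end{equation}
Let $u\in W^{1,t}(B_{32})$ and $f\in L^t(B_{32})$, for some $t>1$, be real functions such that $Lu=f$ and
\begin{equation}\label{IterData}
  \|u\|_{L^1(B_{32})}\le1,\qquad \|u\|_{L^1(B_1)}\le e^{-QM},\qquad
  \|f\|_{L^1(B_{32})}\le e^{-QM}.
\end{equation}
Then $\|u\|_{L^1(B_3)}\le e^{-M}$.
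\end{lemma}

\begin{rem}[On the assumptions]
The solution in Theorem~\ref{MainThm} may be complex, but the drift must be real, since we apply the maximum principle to its truncations. Complex drifts and zero order terms, which are allowed in \cite{LW97} under smallness conditions, are not covered here.

The equation \eqref{MainEq} itself need not obey the maximum principle. For example, $u=1-|x|^2$ solves it with $b=nx/|x|^2\in L^{n,\infty}$.

We do not know whether unique continuation holds in $L^n(\log L)^{-\gamma}$ for $1<\gamma\le2n$.
\end{rem}

We now derive the main theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Taking real and imaginary parts, we may assume that $u$ is real. Suppose that $u=0$ on $B(x_0,2\eta)$. Let $\xi\in\R^n$ be such that the closed $2\eta$-neighbourhood $K$ of the segment $[x_0,x_0+\xi]$ lies in $\Omega$. We show that $u=0$ on $B(x_0+\xi,\eta)$. Since $\eta$ may be decreased at will, this implies that the open set of points near which $u$ vanishes is also closed in $\Omega$, which proves the theorem.

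Normalize $u$ so that $\|u\|_{L^1(K)}\le1$. Choose $\kappa$ such that \eqref{Tail} holds for $t=2$ and for $t=s'$, the exponent conjugate to $s$. Both are less than $n$. Set $A=(Q+1)/\kappa$, take $\delta$ from Lemma~\ref{IterLemma}, and for large integers $j$ define
\[
  M_j=Q^j,\qquad d_j=\frac1{j\log j},\qquad
  H_j=M_j^{(2n+3)/\kappa},\qquad \Lambda_j=e^{AM_j}.
\]
Call a point $c\in\R^n$ \emph{$j$-good} if
\[
  \int_{K\cap B(c,32d_j)}\min(|b|,H_j)^n\le\epsilon_0^n
  \quad\text{and}\quad
  \int_{K\cap B(c,32d_j)}\min(|b|,\Lambda_j)^n\le\delta M_j ,
\]
and let $\mathcal N_j$ be the set of all other points. By Fubini's theorem, Chebyshev's inequality and \eqref{Hyp},
\begin{equation}\label{BadSet}
  |\mathcal N_j|\lesssim d_j^n\bigl(j\log^{n-1}j+j^{n-1}\bigr)\lesssim\frac1{j\log^nj},
\end{equation}
with constants independent of $j$. So $\sum_j|\mathcal N_j|<\infty$, whereas $\sum_jd_j=\infty$.

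We claim that if $j$ is large, $c$ is $j$-good and $B(c,32d_j)\subset K$, then
\begin{equation}\label{Step}
  \|u\|_{L^1(B(c,d_j))}\le e^{-M_{j+1}}
  \quad\Longrightarrow\quad
  \|u\|_{L^1(B(c,3d_j))}\le e^{-M_j}.
\end{equation}
To see this, write $x=c+d_jy$ with $y\in B_{32}$, and put
\begin{align*}
  u^*(y)&=d_j^n\,u(x),& f(y)&=d_j^{n+2}\bigl(\one_{\{|b|>\Lambda_j\}}b\cdot\nabla u\bigr)(x),\\
  b_0(y)&=d_j\bigl(b\one_{\{|b|\le H_j\}}\bigr)(x),&
  b_1(y)&=d_j\bigl(b\one_{\{H_j<|b|\le\Lambda_j\}}\bigr)(x).
\end{align*}
Then $\Delta u^*-(b_0+b_1)\cdot\nabla u^*=f$, and $f\in L^t$ for some $t>1$. The change of variables preserves the $L^1$ norms of the solution and the $L^n$ norms of the drift. Moreover, \eqref{Tail} gives for large $j$
\[
  \|b_1\|_2\le d_j^{1-n/2}M_j^{-2n-3}\le M_j^{-2n-2},\qquad
  \|f\|_1\le\Lambda_j^{-\kappa}\|\nabla u\|_{L^s(K)}\le e^{-QM_j}.
\]
Thus Lemma~\ref{IterLemma} applies with $M=M_j$, and \eqref{Step} follows.

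Now fix a large $\ell$, so that in particular $32d_j<\eta$ and $d_{j-1}\le2d_j$ for $j\ge\ell$. Since $\sum d_j=\infty$, there are $m>\ell$ and numbers
\[
  0=t_m\le t_{m-1}\le\dots\le t_\ell=1\qquad\text{with}\qquad(t_{j-1}-t_j)|\xi|\le d_j .
\]
For $x\in B(x_0,\eta)$ let $c_j=x+t_j\xi$. Outside a set of points $x$ of measure at most $\sum_{j\ge\ell}|\mathcal N_j|$, each $c_j$ is $j$-good. For such $x$ we have $u=0$ on $B(c_m,d_m)$, and $B(c_{j-1},d_{j-1})\subset B(c_j,3d_j)$. Using \eqref{Step} for $j=m,m-1,\dots,\ell+1$ we obtain
\[
  \frac1{|B_{d_\ell}|}\int_{B(x+\xi,d_\ell)}|u|\lesssim d_\ell^{-n}e^{-M_{\ell+1}} .
\]
By \eqref{BadSet}, these averages tend to zero in measure on $B(x_0,\eta)$ as $\ell\to\infty$. They also converge to $|u(x+\xi)|$ for almost every $x$. Hence $u=0$ on $B(x_0+\xi,\eta)$.
\end{proof}

\section{Preliminaries on operators with bounded drift}\label{s:prelim}

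In this section $b$ is real and bounded, and all functions are real. We use the following classical facts, see \cite[Chapter 9]{GT01}.
\begin{itemize}
\item Solutions of $Lv=0$ in $W^{1,t}_{\rm loc}$, $t>1$, belong to $W^{2,q}_{\rm loc}$ for all $q<\infty$ and obey the maximum principle.
\item The Dirichlet problem for $L$ in a smooth bounded domain is well posed in $W^{2,t}$, for $1<t<\infty$.
\item If $w\in W^{2,n}(D)$ vanishes on $\partial D$ and $\|b\|_{L^n(D)}\le1$, the Aleksandrov--Bakelman--Pucci estimate gives
\begin{equation}\label{ABP}
  \sup_D|w|\lesssim\operatorname{diam}(D)\,\|Lw\|_{L^n(D)} .
\end{equation}
\end{itemize}
What matters below is how the constants depend on $\int|b|^n$. To control them we pass through thin shells and tubes on which $b$ is small in $L^n$. Arguments of this kind appear in Safonov's work \cite{S10} on the Harnack inequality.

We begin with interior estimates, where the dependence is polynomial.

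\begin{lemma}\label{Local}
If $Lv=0$ in $B(x,4\rho)$ and $\int_{B(x,4\rho)}|b|^n\le N$, then
\[
  \sup_{B(x,\rho)}|v|+\|\nabla v\|_{L^n(B(x,\rho))}
  \lesssim(1+N)^{n+1}\rho^{-n}\|v\|_{L^1(B(x,4\rho))}.
\]
\end{lemma}

\begin{proof}
We first observe that there is $\epsilon>0$ such that, on any ball where $Lv=0$,
\begin{equation}\label{SmallSup}
  \|b\|_{L^n(B(y,2r))}\le\epsilon\quad\Longrightarrow\quad
  \sup_{B(y,r)}|v|\lesssim r^{-n}\|v\|_{L^1(B(y,2r))}.
\end{equation}
By scaling take $B(y,r)=B_1$, and let $t=3n/4$. If $w$ has compact support in $B_2$, then
\[
  \|b\cdot\nabla w\|_t\le\epsilon\|\nabla w\|_{3n}\lesssim\epsilon\|\nabla^2w\|_t .
\]
So $\|\nabla^2w\|_t\lesssim\|Lw\|_t$ for small $\epsilon$, by the Calder\'on--Zygmund inequality. Apply this to cut-offs of $v$. Since $W^{1,t}\subset L^{3n}$, we get
\[
  \|v\|_{W^{2,t}(B_{r'})}\lesssim(r''-r')^{-2}\|v\|_{W^{1,t}(B_{r''})},
  \qquad 1\le r'<r''\le\tfrac32 .
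\]
Interpolating $W^{1,t}$ between $W^{2,t}$ and $L^1$, and absorbing in the usual way, gives $\|v\|_{W^{2,t}(B_1)}\lesssim\|v\|_{L^1(B_2)}$. As $t>n/2$, this proves \eqref{SmallSup}.

For the lemma we may assume $B(x,\rho)=B_1$. Let $r=c/(1+N)$, with $c$ small. By the pigeonhole principle there is $R\in[2,3]$ such that the $L^n$ norm of $b$ on $\{\,||x|-R|<2r\}$ is at most $\epsilon$. We use \eqref{SmallSup} at each point of $\partial B_R$, and then the maximum principle. This gives
\[
  S:=\sup_{B_2}|v|\lesssim(1+N)^n\|v\|_{L^1(B_4)} .
\]

Next take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Set $X=\|\chi\nabla v\|_n$ and $Y=\|\chi^2\nabla^2v\|_{n/2}$. Integrating by parts, as in the Gagliardo--Nirenberg inequality,
\[
  X^n=-\int v\operatorname{div}\bigl(\chi^n|\nabla v|^{n-2}\nabla v\bigr)
  \lesssim SX^{n-2}Y+SX^{n-1}.
\]
Since $n/2>1$, the Calder\'on--Zygmund inequality for $\chi^2v$ gives $Y\lesssim(1+N^{1/n})X+S$. Therefore $X^2\lesssim(1+N^{1/n})SX+S^2$, and so $X\lesssim(1+N^{1/n})S$.
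\end{proof}

The next lemma compares the harmonic measures of the two boundary spheres of an annulus. The factor $2^{2-n}$ is exact for the Laplacian, and it is important that no further constant multiplies it.

\begin{lemma}\label{Annulus}
Let $D=\{\frac12<|x|<2\}$ and $a=\|b\|_{L^n(D)}$. Let $L\phi=0$ in $D$, with $\phi=1$ on $\partial B_{1/2}$ and $\phi=0$ on $\partial B_2$. Then $P=\max_{\partial B_1}\phi$ satisfies $P<1$ and
\[
  \frac P{1-P}\le2^{2-n}\exp\bigl(C(a+a^n)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\phi_0$ be the harmonic function with the same boundary values. It is radial and decreasing, and its value $P_0$ on $\partial B_1$ satisfies $P_0/(1-P_0)=2^{2-n}$. Since $L(\phi-\phi_0)=b\cdot\nabla\phi_0$, estimate \eqref{ABP} gives $|\phi-\phi_0|\lesssim a$ when $a\le1$. Hence there is $\epsilon>0$ such that, for $a\le\epsilon$, the lemma holds and in addition
\begin{equation}\label{Barrier}
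  \phi\ge P_0/2\qquad\text{on }\{\tfrac12\le|x|\le1\}.
\end{equation}

For $a>\epsilon$ it is enough to prove that $1-P\ge\exp(-C(1+a^n))$. Let $\psi=1-\phi$, extended by $1$ outside $B_2$, and set $b=0$ outside $D$. Suppose that $B(y,4\rho)\subset\{|x|>\frac12\}$ and $\|b\|_{L^n(B(y,4\rho))}\le\epsilon$. We claim that
\begin{equation}\label{Growth}
  \inf_{B(y,2\rho)}\psi\ge\frac{P_0}2\inf_{B(y,\rho)}\psi .
\end{equation}
Indeed, $D'=\{\rho<|x-y|<4\rho\}$ is a rescaled copy of $D$. Let $\phi'$ be the analogue of $\phi$ on $D'$, and let $\theta=\inf_{B(y,\rho)}\psi\le1$. Then $\psi\ge\theta\phi'$ outside $B_2$ and on $\partial(D'\cap D)$, hence in all of $D'$. Now \eqref{Barrier}, applied to $\phi'$, gives \eqref{Growth}.

Take $\rho=c/(1+a^n)$, with $c$ small. Among the spheres $\partial B_R$ with $R\in[\frac35,\frac9{10}]$ we can find $\gtrsim1/\rho$ whose $4\rho$-neighbourhoods are disjoint. The same is true of the segments $\{t\omega:\frac35\le t\le3\}$ with $|\omega|=1$. So we can choose one sphere and one segment such that the $L^n$ norm of $b$ on each of the two neighbourhoods is at most $\epsilon$.

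On $B(3\omega,\rho)$ we have $\psi=1$. Any point of $\partial B_R$ can be reached from $3\omega$ in at most $C/\rho$ steps of length at most $\rho$, moving first along the segment and then along the sphere. By \eqref{Growth}, $\psi\ge(P_0/2)^{C/\rho}$ on $\partial B_R$. The maximum principle in $\{R<|x|<2\}$ gives the same bound on $\partial B_1$.
\end{proof}

Multiplying these estimates over dyadic scales, we obtain a bound for the inverse of $L$. Its constant is a small power of $\|b\|_\infty$ when $\int|b|^n$ is a small multiple of $\log\|b\|_\infty$.

\begin{prop}\label{Inverse}
Suppose that $|b|\le\Lambda$ on $B_{32}$, where $\Lambda\ge2$, and that $\int_{B_{32}}|b|^n\le N$. For every $f\in L^t(B_{32})$, $1<t<\infty$, there is $h\in W^{2,t}(B_{32})$ such that $Lh=f$ and
\[
  \|h\|_{L^1(B_{32})}\lesssim
  \exp\Bigl(CN+CN^{\frac1n}(\log\Lambda)^{1-\frac1n}\Bigr)\|f\|_{L^1(B_{32})}.
\]
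\end{prop}

\begin{proof}
Extend $b$ by zero. Let $r_j=2^{6-j}$, and let $J$ be the least integer with $r_J\Lambda\le c$, for a small constant $c$. Thus $J\lesssim\log\Lambda$.

Split $f$ into finitely many pieces with disjoint supports, each of one sign and each supported in a ball of radius $r_{J+2}$. It is then enough to bound the solution of
\[
  Lh=-g\ \text{ in }B(y,r_0),\qquad h=0\ \text{ on }\partial B(y,r_0),
\]
where $y\in B_{32}$ and $g\ge0$ vanishes outside $B(y,r_{J+2})$. Note that $B(y,r_0)\supset B_{32}$. By density we may assume that $g$ is bounded, so that $h$ is continuous and nonnegative.

For $0\le j\le J+1$ let $m_j=\max_{\partial B(y,r_j)}h$. By the maximum principle $h\le m_j$ outside $B(y,r_j)$. In particular $0=m_0\le m_1\le\dots\le m_{J+1}$.

For $1\le j\le J$ consider $D_j=\{r_{j+1}<|x-y|<r_{j-1}\}$. Let $a_j$, $\phi_j$, $P_j$ be the quantities of Lemma~\ref{Annulus} for this annulus. In $D_j$ we have $h\le m_{j-1}+(m_{j+1}-m_{j-1})\phi_j$. Evaluating on $\partial B(y,r_j)$ and rearranging,
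\begin{equation}\label{Flux}
  m_j-m_{j-1}\le\frac{P_j}{1-P_j}(m_{j+1}-m_j)
  \le2^{2-n}e^{C(a_j+a_j^n)}(m_{j+1}-m_j).
\end{equation}

To bound the last increment, let $Lh'=-g$ in $B(y,r_J)$ with zero boundary values. Then $h\le m_J+h'$ in that ball. The gradient bound for the Green function of the Laplacian in a ball gives
\[
  \|\nabla h'\|_1\lesssim r_J\|\Delta h'\|_1\le r_J\|g\|_1+r_J\Lambda\|\nabla h'\|_1 .
\]
The last term is absorbed if $c$ is small, and then $\|h'\|_1\lesssim r_J^2\|g\|_1$ by Poincar\'e's inequality. We apply Lemma~\ref{Local} to $h'$ on the balls of radius $r_{J+2}$ centred on $\partial B(y,r_{J+1})$. There $Lh'=0$ and $\int|b|^n\lesssim1$. It follows that
\[
  m_{J+1}-m_J\le\max_{\partial B(y,r_{J+1})}h'\lesssim r_J^{2-n}\|g\|_1 .
\]

Let $\Theta=\exp\bigl(C\sum_{j=1}^J(a_j+a_j^n)\bigr)$. Iterating \eqref{Flux} we get $m_j-m_{j-1}\lesssim\Theta r_j^{2-n}\|g\|_1$. Since $n\ge3$, summation gives $m_j\lesssim\Theta r_j^{2-n}\|g\|_1$. Consequently
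\[
  \|h\|_1\lesssim\sum_{j=1}^Jm_jr_j^n+\|h'\|_1\lesssim\Theta\|g\|_1 .
\]
Finally, $\sum_ja_j^n\le2N$, and $\sum_ja_j\le(2N)^{1/n}J^{1-1/n}$ by H\"older's inequality.
\end{proof}

\section{Proof of the Iteration Lemma}\label{s:iter}

We first replace $u$ by an exact solution, and then estimate a Kelvin transform of that solution with exponential weights. The treatment of $b_0$ is Wolff's argument \cite{W92}, which was used for three-sphere inequalities in \cite{MV12}. The source $f$ and the part $b_1$ are handled by the results of Section~\ref{s:prelim}.

\subsection{Exponential weights}
We quote two results. The first is the Carleman inequality of Kenig, Ruiz and Sogge.

\begin{prop}[\cite{KRS87}]\label{KRS}
For all $k\in\R^n$ and all compactly supported $z\in W^{2,p}(\R^n)$,
\[
  \|\ek z\|_{p'}\lesssim\|\ek\Delta z\|_p .
\]
\end{prop}

The second is Wolff's lemma on measures.

\begin{prop}[{\cite[Lemma 1]{W92}}]\label{Wolff}
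Let $\mu$ be a nonzero, finite, absolutely continuous positive measure on $\R^n$ with compact support. Put $d\mu_k=\ek d\mu$, and let $\mathcal B\subset\R^n$ be a convex body. Then there are points $k_j\in\mathcal B$ and pairwise disjoint convex bodies $E_j$ such that
\[
  \mu_{k_j}(E_j)\ge\tfrac12\mu_{k_j}(\R^n)\qquad\text{and}\qquad
  \sum_j|E_j|^{-1}\gtrsim|\mathcal B| .
\]
\end{prop}

We also need a standard consequence of Proposition~\ref{KRS}.

\begin{lemma}\label{Gradient}
If $|k|\ge1$, $E$ is measurable and $z\in W^{2,p}(\R^n)$ has compact support, then
\[
  \|\ek\D z\|_{L^2(E)}\lesssim\bigl(1+|k||E|^{1/n}\bigr)\|\ek\Delta z\|_p .
\]
\end{lemma}

\begin{proof}
Let $\zeta=\ek z$. Then $\ek\nabla z=(\nabla-k)\zeta$ and $\ek\Delta z=(\nabla-k)^2\zeta$. With a smooth Fourier cut-off at scale $|k|$, write $\zeta=\zeta_1+\zeta_2$, where $\zeta_1$ has frequencies $|\xi|\le4|k|$ and $\zeta_2$ has frequencies $|\xi|\ge2|k|$.

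For $|\xi|\ge2|k|$ the symbol of $(\nabla-k)^2$ has modulus at least $\frac34|\xi|^2$. Plancherel's theorem and the embedding $L^p\subset\dot H^{-1}$ therefore give $\|(\nabla-k)\zeta_2\|_2\lesssim\|\ek\Delta z\|_p$. By Bernstein's inequality,
\[
  \|(\nabla-k)\zeta_1\|_{p'}+\|\zeta\|_{p'}\lesssim|k|\|\zeta\|_{p'} .
\]
We conclude by Proposition~\ref{KRS} and H\"older's inequality on $E$, since $\frac12-\frac1{p'}=\frac1n$.
\end{proof}

\subsection{The corrected solution}
Assume \eqref{IterDrift} and \eqref{IterData}. Apply Proposition~\ref{Inverse} with $\Lambda=e^{AM}$ and $N=\delta M$. Its constant is at most $C\exp\bigl(C(\delta+\delta^{1/n}A)M\bigr)$. We fix $\delta$ so small that this is at most $e^M$ for large $M$. We obtain $h$ with
\begin{equation}\label{hSmall}
  Lh=f,\qquad\|h\|_{L^1(B_{32})}\le e^{-224M}.
\end{equation}
The function $v=u-h$ solves $Lv=0$ in $B_{32}$. It satisfies $\|v\|_{L^1(B_{32})}\le2$ and $\|v\|_{L^1(B_1)}\le e^{-220M}$. By Lemma~\ref{Local},
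\begin{equation}\label{vSup}
  \sup_{B_8}|v|\lesssim M^{n+1},\qquad\sup_{B_{1/4}}|v|\lesssim M^{n+1}e^{-220M}.
\end{equation}

Fix $y_0\in\partial B_3$. Our aim is to prove that $|v(y_0)|\le e^{-2M}$. On the annulus $\mathcal A=\{\frac18\le|x|\le7\}$ define
\[
  w(x)=|x|^{2-n}v\Bigl(\frac x{|x|^2}\Bigr),\qquad
  \beta_i(x)=\Bigl|b_i\Bigl(\frac x{|x|^2}\Bigr)\Bigr|,\quad i=0,1,
\]
and let $\beta_i=0$ elsewhere. Since $\Delta w(x)=|x|^{-n-2}(\Delta v)(x/|x|^2)$, we have
\begin{equation}\label{wEq}
  |\Delta w|\lesssim(\beta_0+\beta_1)\D w\ \text{ in }\mathcal A,\qquad
  \|\beta_0\|_n\lesssim\epsilon_0,\qquad\|\beta_1\|_2\lesssim M^{-2n-2}.
\end{equation}
The point $y_0$ corresponds to $x_0=y_0/9$, and $|x_0|=\frac13$. We let $k$ range over the closed ball $\mathcal B$ with centre $90Mx_0$ and radius $M$. Then
\begin{equation}\label{kRange}
  29M\le|k|\le31M,\qquad k\cdot x_0\ge\tfrac{29}3M .
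\end{equation}
On the set $Z=\{\frac18\le|x|\le\frac15\}\cup\{4\le|x|\le7\}$, the bounds \eqref{vSup} give
\begin{equation}\label{ZBound}
  \sup_Z\ek|w|\lesssim M^{n+1}\bigl(e^{31M/5}+e^{217M-220M}\bigr)\lesssim M^{n+1}e^{31M/5}.
\end{equation}

Fix a smooth function $0\le\chi\le1$ that is supported in $\{\frac17\le|x|\le6\}$ and equals $1$ on $\{\frac16\le|x|\le5\}$. For $S\subset\supp\chi$ let $S^*$ be the $C/M$-neighbourhood of $S$. For a suitable $C$,
\begin{equation}\label{WeightedLocal}
  \sup_S\ek|w|+\|\ek\D w\|_{L^n(S)}\lesssim M^{2n+1}\|\ek w\|_{L^1(S^*)}.
\end{equation}
To see this, cover the image of $S$ under the inversion by balls of radius $\rho=1/M$ whose fourfold dilates have bounded overlap. Apply Lemma~\ref{Local} to $v$ on each ball, with $N=M$, and add up. Here we use that the inversion is a smooth diffeomorphism near $\mathcal A$, and that $\ek$ varies by a bounded factor over distances $O(1/M)$.

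\subsection{Estimating the Laplacian}
Set
\[
  z=\chi w,\qquad F(k)=\|\ek\Delta z\|_p,\qquad T=\supp\nabla\chi .
\]
The quantity $F(k)$ is finite, because $b$ is bounded. By \eqref{wEq},
\begin{equation}\label{Split}
  |\Delta z|\lesssim
  \underbrace{(1+\beta_0)\one_T\,\D w}_{\text{cut-off error}}
  +\underbrace{\beta_1\chi\,\D w}_{\text{concentrated drift}}
  +\underbrace{\beta_0\,\D z}_{\text{small drift}} .
\end{equation}
We shall show that
\begin{equation}\label{Goal}
  F(k)\le e^{7M}\qquad\text{for some }k\in\mathcal B .
\end{equation}

\subsubsection{Cut-off error}
We may assume $\epsilon_0\le1$, so that $\|1+\beta_0\|_{L^2(T)}\lesssim1$. For large $M$ we have $T^*\subset Z$. H\"older's inequality, \eqref{WeightedLocal} and \eqref{ZBound} give
\[
  \|\ek(1+\beta_0)\one_T\D w\|_p\lesssim\|\ek\D w\|_{L^n(T)}\lesssim M^{3n+2}e^{31M/5}.
\]

\subsubsection{Concentrated drift}
For large $M$ we have $(\supp\chi)^*\subset\mathcal A$, and $w=z$ on $\mathcal A\setminus Z$. By \eqref{wEq}, \eqref{WeightedLocal}, Proposition~\ref{KRS} and \eqref{ZBound},
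\begin{align*}
  \|\ek\beta_1\chi\D w\|_p
  &\le\|\beta_1\|_2\|\ek\D w\|_{L^n(\supp\chi)}\\
  &\lesssim M^{-1}\bigl(\|\ek z\|_{p'}+\|\ek w\|_{L^1(Z)}\bigr)
  \lesssim M^{-1}F(k)+M^ne^{31M/5}.
\end{align*}
We insert the last two estimates in \eqref{Split} and absorb the term $M^{-1}F(k)$. For large $M$ this gives
\begin{equation}\label{Reduced}
  F(k)\le C\|\ek\beta_0\D z\|_p+\tfrac12e^{7M}\qquad\text{for all }k\in\mathcal B .
\end{equation}

\subsubsection{Small drift}
Suppose that \eqref{Goal} is false. Then \eqref{Reduced} implies
\[
  0<F(k)\lesssim\|\ek\beta_0\D z\|_p\qquad\text{for all }k\in\mathcal B .
\]
Apply Proposition~\ref{Wolff} to the nonzero measure $d\mu=(\beta_0\D z)^p\,dx$ and the convex body $p\mathcal B$. We find $k_j\in\mathcal B$ and disjoint sets $E_j$, with $\sum_j|E_j|^{-1}\gtrsim M^n$, such that
\[
  F(k_j)\lesssim\|e^{k_j\cdot x}\beta_0\D z\|_{L^p(E_j)}
  \lesssim\|\beta_0\|_{L^n(E_j)}\bigl(1+M|E_j|^{1/n}\bigr)F(k_j).
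\]
The second inequality follows from H\"older's inequality and Lemma~\ref{Gradient}. We divide by $F(k_j)$, raise to the power $n$ and sum over $j$:
\[
  \epsilon_0^n\gtrsim\sum_j\|\beta_0\|_{L^n(E_j)}^n
  \gtrsim\sum_j\min\Bigl(1,\frac1{M^n|E_j|}\Bigr)\gtrsim1 .
\]
All the constants here depend only on $n$. This is a contradiction if $\epsilon_0=\epsilon_0(n)$ is small, so \eqref{Goal} holds.

\subsubsection{Conclusion of the proof}
Take $k$ as in \eqref{Goal}. Since $\chi=1$ near $x_0$, estimate \eqref{WeightedLocal} with $S=\{x_0\}$ and Proposition~\ref{KRS} give
\[
  e^{k\cdot x_0}|w(x_0)|\lesssim M^{2n+1}\|\ek z\|_{p'}\lesssim M^{2n+1}e^{7M}.
\]
By \eqref{kRange}, $|v(y_0)|\lesssim M^{2n+1}e^{-8M/3}$, so $|v(y_0)|\le e^{-2M}$ for large $M$. The point $y_0\in\partial B_3$ was arbitrary, and the maximum principle gives $|v|\le e^{-2M}$ in $B_3$. Together with \eqref{hSmall} this yields
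\[
  \|u\|_{L^1(B_3)}\le|B_3|e^{-2M}+e^{-224M}\le e^{-M}
\]
for $M\ge M_0$. Lemma~\ref{IterLemma} is proved. \qed

\section{A logarithmically supercritical counterexample}\label{s:example}

We now prove Theorem~\ref{Example}. Like the examples in \cite{KN00,KT02}, the solution is built from harmonic functions whose poles are smoothed at very small scales. Here we keep count of the poles and of their scales. The constants may depend on a small $\epsilon>0$, which is chosen at the end. The index $j$ runs over $j\ge j_0$, where $j_0$ is large in terms of $\epsilon$.

\subsection{The solution}
Set
\[
  R_j=1-j^{-\epsilon},\qquad d_j=c\,j^{-1-\epsilon},\qquad
  h_j=d_j^{2+\epsilon},\qquad r_j=\exp(-j^{1-\epsilon}).
\]
We take $c$ so small that the shells $S_j=\{\,||x|-R_j|\le2d_j\}$ are disjoint. For large $j_0$ they lie outside $B_{1/2}$.

Let $\Gamma=-c_n|x|^{2-n}$ be the fundamental solution of the Laplacian. Let $\sigma_j$ be the surface measure of $\partial B_{R_j}$, with total mass $|\sigma_j|$. Define
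\[
  U_j=\Gamma*\sigma_j-|\sigma_j|\Gamma=c_n|\sigma_j|\bigl(|x|^{2-n}-R_j^{2-n}\bigr)_+,
  \qquad U=\sum_j2^{-j}U_j .
\]
The function $U$ vanishes outside $B_1$. In $B_1\setminus\{0\}$ it is harmonic away from the spheres $\partial B_{R_j}$. All the $U_j$ are radially nonincreasing, so $|\nabla U|\gtrsim2^{-j}$ on $S_j\setminus\partial B_{R_j}$.

We replace each $\sigma_j$ by concentrated masses. Let $(x_{j,i})_i$ be a maximal $h_j$-separated subset of $\partial B_{R_j}$. It has $\lesssim h_j^{1-n}$ points. Its Voronoi cells on the sphere have diameter at most $2h_j$ and area $m_{j,i}\approx h_j^{n-1}$. Fix a radial $\varrho\in C_c^\infty(B_1)$ with $\varrho\ge0$, $\varrho(0)>0$ and $\int\varrho=1$, and put
\[
  \mu_j=\sum_im_{j,i}\,r_j^{-n}\varrho\Bigl(\frac{\,\cdot\,-x_{j,i}}{r_j}\Bigr).
\]
Let $\chi_j$ be a smooth cut-off that is supported in $S_j$, equals $1$ on $S_j'=\{\,||x|-R_j|\le d_j\}$, and satisfies $|\partial^\alpha\chi_j|\le C_\alpha d_j^{-|\alpha|}$. For $|x|\ge\frac12$ define
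\[
  u=U+\sum_j2^{-j}w_j,\qquad w_j=\chi_j\,\Gamma*(\mu_j-\sigma_j).
\]
Extend $u$ smoothly and radially to $B_{1/2}$, so that $\partial_ru<0$ for $x\ne0$ and $u+|x|^2$ is constant near the origin.

On $S_j'$ we have
\begin{equation}\label{InShell}
  u=2^{-j}(\Gamma*\mu_j+G_j),\qquad G_j=-|\sigma_j|\Gamma+\sum_{l>j}2^{j-l}U_l ,
\end{equation}
where $G_j$ is harmonic and each of its derivatives is bounded uniformly in $j$. On $S_j\setminus S_j'$ we compare $\mu_j$ with $\sigma_j$ cell by cell, and get
\begin{equation}\label{Riemann}
  |\partial^\alpha\Gamma*(\mu_j-\sigma_j)(x)|
  \le C_\alpha h_j\int\frac{d\sigma_j(y)}{|x-y|^{n-1+|\alpha|}}
  \le C_\alpha' h_jd_j^{-|\alpha|}\log\frac1{d_j}.
\end{equation}
Thus $u$ is smooth in $B_1$. On $S_j$, and between $S_j$ and $S_{j+1}$, its derivatives of order $m$ are $O(2^{-j}r_j^{-n-m})$, which tends to zero as $j\to\infty$. Hence $u\in C_c^\infty(\R^n)$.

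\subsection{The drift}
Let $b=\Delta u\,\nabla u/|\nabla u|^2$ where $\nabla u\ne0$, and $b=0$ elsewhere. There are three kinds of regions in which $\Delta u$ may be nonzero.

In $B_{1/2}$ the only critical point of $u$ is the origin, and $|b|\lesssim1/|x|$.

In $S_j\setminus S_j'$, estimate \eqref{Riemann} gives $|\nabla w_j|+|\Delta w_j|\lesssim d_j^\epsilon\log(1/d_j)$, which is small. So $|\nabla u|\gtrsim2^{-j}$ and $|b|\le1$ there.

It remains to consider the balls $B(x_{j,i},r_j)$. By \eqref{InShell}, for $|y|\le1$,
\[
  u(x_{j,i}+r_jy)=2^{-j}m_{j,i}\,r_j^{2-n}\bigl(\Phi(y)+\Psi(y)\bigr),\qquad\Phi=\Gamma*\varrho,
\]
where $\Psi$ is harmonic. The other masses lie at distance at least $h_j/2$, and $r_j$ decays faster than any power of $j$. Therefore $\nabla\Psi\to0$ in $C^1(\overline{B_1})$ as $j\to\infty$, uniformly in $i$.

The field $\nabla\Phi$ vanishes only at the origin, and $\nabla^2\Phi(0)=\frac{\varrho(0)}nI$. By the inverse function theorem, $\nabla(\Phi+\Psi)$ has exactly one zero $y_*$ in $\overline{B_1}$, and $|\nabla(\Phi+\Psi)(y)|\gtrsim|y-y_*|$. Also $\Delta(\Phi+\Psi)=\varrho$ is bounded. Hence
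\[
  |b(x)|\lesssim\frac1{|x-x_*|}\quad\text{on }B(x_{j,i},r_j),\qquad x_*=x_{j,i}+r_jy_* .
\]

It follows that $\Delta u=b\cdot\nabla u$ outside a countable set. The first two kinds of regions contribute a finite amount to $\int|b|^n\log^{-\gamma}(2+|b|)$. Each ball $B(x_{j,i},r_j)$ contributes at most
\[
  C\int_0^{2r_j}\frac{dr}{r\log^\gamma(1/r)}\lesssim j^{(1-\epsilon)(1-\gamma)} .
\]
The total contribution of the balls is therefore at most
\[
  C\sum_jj^{(1+\epsilon)(2+\epsilon)(n-1)+(1-\epsilon)(1-\gamma)} .
\]
As $\epsilon\to0$ the exponent tends to $2n-1-\gamma<-1$. So the series converges for small $\epsilon$, and Theorem~\ref{Example} is proved. \qed

\begin{thebibliography}{KRS87}

\bibitem[CET24]{CET24}
P.~Caro, S.~Ervedoza, and L.~Thabouti, \emph{Quantitative unique continuation for non-regular perturbations of the Laplacian}, arXiv:2411.19021.

\bibitem[DZ17]{DZ17}
B.~Davey and J.~Zhu, \emph{Quantitative uniqueness of solutions to second order elliptic equations with singular lower order terms}, arXiv:1702.04742.

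\bibitem[GT01]{GT01}
D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, Classics in Mathematics, Springer, Berlin, 2001.

\bibitem[JK85]{JK85}
D.~Jerison and C.~E. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, with an appendix by E.~M. Stein, Ann. of Math. (2) \textbf{121} (1985), 463--494.

\bibitem[KN00]{KN00}
C.~E. Kenig and N.~Nadirashvili, \emph{A counterexample in unique continuation}, Math. Res. Lett. \textbf{7} (2000), 625--630.

\bibitem[KRS87]{KRS87}
C.~E. Kenig, A.~Ruiz, and C.~D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. \textbf{55} (1987), 329--347.

\bibitem[KT01]{KT01}
H.~Koch and D.~Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. \textbf{54} (2001), 339--360.

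\bibitem[KT02]{KT02}
H.~Koch and D.~Tataru, \emph{Sharp counterexamples in unique continuation for second order elliptic equations}, J. Reine Angew. Math. \textbf{542} (2002), 133--146.

\bibitem[LW97]{LW97}
G.~Lu and T.~Wolff, \emph{Unique continuation with weak type lower order terms}, Potential Anal. \textbf{7} (1997), 603--614.

\bibitem[MV12]{MV12}
E.~Malinnikova and S.~Vessella, \emph{Quantitative uniqueness for elliptic equations with singular lower order terms}, Math. Ann. \textbf{353} (2012), 1157--1181.

\bibitem[Saf10]{S10}
M.~V. Safonov, \emph{Non-divergence elliptic equations of second order with unbounded drift}, Nonlinear partial differential equations and related topics, Amer. Math. Soc. Transl. Ser. 2, vol.~229, 2010, pp.~211--232.

\bibitem[Wol92]{W92}
T.~Wolff, \emph{A property of measures in $\R^N$ and an application to unique continuation}, Geom. Funct. Anal. \textbf{2} (1992), 225--284.

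\bibitem[Wol94]{W94}
T.~Wolff, \emph{A counterexample in a unique continuation problem}, Comm. Anal. Geom. \textbf{2} (1994), 79--102.

\end{thebibliography}
\end{document}
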